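\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\G}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

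\begin{document}

\title[Unique continuation for $p$-harmonic functions]
{Unique continuation and strong comparison fail for $p$-harmonic functions, $p$ near $2$, in every nonabelian Carnot group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in the Heisenberg group $\HH^1$, in all groups of Heisenberg type, and in fact in every nonabelian Carnot group, there exist nonconstant $p$-harmonic functions which vanish on an open set, for every $p\ne2$ sufficiently close to $2$. The strong comparison principle fails as well. The proof rests on the construction of entire $p$-harmonic functions which grow exponentially along a vertical hyperplane and decay like a Gaussian away from it. These solutions have no linear counterpart.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Harmonic functions on a connected open set have two rigidity properties on which much of potential theory depends:
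\begin{itemize}
\item[(UC)] \emph{unique continuation}: a solution which vanishes on a nonempty open subset vanishes identically;
\item[(SC)] \emph{strong comparison}: two solutions $u\le v$ which agree at one point agree everywhere.
\end{itemize}
It is a long-standing problem whether the weak solutions of
\[
\dv(|\nabla u|^{p-2}\nabla u)=0,\qquad 1<p<\infty,
\]
share these properties. The difficulty lies at the critical points of $u$, where the equation degenerates. In two dimensions these points are isolated, and the work of Bojarski and Iwaniec \cite{BI}, Alessandrini \cite{A} and Manfredi \cite{Man} gives the following answer.

\begin{theorem}\label{T:plane}
For $1<p<\infty$, the $p$-harmonic functions on a domain of $\R^2$ satisfy {\rm (UC)} and {\rm (SC)}.
\end{theorem}

In higher dimensions both questions are open when $p\ne2$; see \cite{GM} and \cite{Me} for partial results. The counterexamples of Pli\'s \cite{P} and Martio \cite{Mar} concern equations whose variable coefficients are constructed together with the solution.

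In this paper we consider the same questions in a Carnot group $\G$. This is a connected, simply connected Lie group whose Lie algebra is stratified, $\mathfrak g=V_1\oplus\dots\oplus V_r$, with an inner product on $V_1$. From now on $\nabla$ and $\dv$ denote the horizontal gradient and divergence with respect to an orthonormal basis of $V_1$, and $W^{1,p}$ is the horizontal Sobolev space. A continuous function $u\in W^{1,p}_{\rm loc}$ is \emph{$p$-harmonic} if it is a weak solution of
\[
\cL_pu=\dv(|\nabla u|^{p-2}\nabla u)=0 .
\]

For the sub-Laplacian $\cL=\cL_2$, both (UC) and (SC) hold by the theorems of Bony \cite{Bo}. Bahouri \cite{Ba} showed that (UC) can be destroyed by adding a suitably constructed smooth potential; see \cite{GLa} for positive results in that setting. A good deal of the linear theory survives when $p\neq2$. The Harnack inequality, and with it the strong maximum principle, holds in every Carnot group \cite{CDG}. In groups of Heisenberg type, Garofalo and Tyson \cite{GT}, extending \cite{LM}, even found a superposition principle for the fundamental solutions. Capogna and Zhou \cite{CZ} proved (SC) for sufficiently smooth solutions, provided that one of them has no critical points.

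Our main result shows that neither (UC) nor (SC) survives.

\begin{theorem}\label{T:main}
Let $\G$ be a nonabelian Carnot group. There exists $\ve_0>0$ such that, whenever $0<|p-2|<\ve_0$, there are a connected open set $\Omega\subset\G$ and bounded $p$-harmonic functions $u,v$ in $\Omega$ with the following properties:
\begin{itemize}
\item[1)] $u$ and $v$ are not constant, but both vanish on the same nonempty open subset of $\Omega$;
\item[2)] $u\le v$ in $\Omega$, and $u\not\equiv v$.
\end{itemize}
\end{theorem}

No potential or coefficient is at our disposal here. Moreover, the theorem covers $\HH^1$ and all groups of Heisenberg type, where harmonic functions are real analytic.

It suffices to treat the possibly anisotropic Heisenberg groups $\HH=\R^{2n+1}$, with horizontal frame
\begin{equation}\label{frame}
X_j=\partial_{x_j},\qquad Y_j=\partial_{y_j}+\lambda_jx_j\partial_t,\qquad 1=\lambda_1\le\dots\le\lambda_n .
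\end{equation}
Indeed, a nonzero linear functional on $V_2$ defines a nonzero skew form on $V_1$. Bringing this form to normal form, we obtain a surjective homomorphism $\pi:\G\to\HH$ which sends an orthonormal basis of $V_1$ to the fields \eqref{frame} and to zeros. If $u$ is $p$-harmonic, then so is $u\circ\pi$, as one sees by integrating test functions along the fibers.

We write $Q=2n+2$, and we denote Carnot--Carath\'eodory balls in $\HH$ by $B(g,r)$, or by $B_r$ if the center is the identity. Most of the paper is devoted to the following result.

\begin{theorem}\label{T:sheet}
If $p\ne2$ is sufficiently close to $2$, then there exist a $p$-harmonic function $U$ on $\HH$ and constants $\ka,c,C>0$ such that
\begin{equation}\label{decay}
|U|\le Ce^{\ka y_1-cx_n^2},
\end{equation}
and, for every $R\geq1$,
\begin{equation}\label{nondeg}
\int_{B_R\cap\{|x_n|<1\}}|\nabla U|^{-2Q|p-2|}\le Ce^{CR}.
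\end{equation}
\end{theorem}

Dilating $U$ by a large factor $R$ produces a thin sheet, which grows only like $e^{\ka Ry_1}$ but decays like $e^{-cR^2x_n^2}$. To a much weaker solution such a sheet looks like a conductor if $p>2$, and like an insulator if $p<2$. In either case it acts as a screen. We prove Theorem \ref{T:main} in Section \ref{S:main} by stacking infinitely many screens.

The function $U$ has the form $e^{\ka y_1}F$, where $F$ is antiperiodic in $t$. For $p=2$ the equation for $F$ has only the trivial solution, but the inverse of the corresponding operator has norm about $e^{\ka^2}$. We will show that, for suitable $\ka$ with $\ka^2$ comparable to $\log(1/|p-2|)$, the nonlinearity near the critical points of $U$ turns an approximate solution into an exact one.

Some of the ideas have well-known antecedents. Exponential $p$-harmonic functions, and lacunary series built from them, go back to Wolff \cite{W}. Accumulating layers of increasing frequency appear in \cite{P} and \cite{Ba}. Linear eigenvalue problems in $\ka$ are a standard tool for disproving analytic hypoellipticity, see \cite{Ch}. A regular perturbation from $p=2$ was recently used for a different counterexample in \cite{ACP}.

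\section{Calculus on Heisenberg groups}\label{S:calc}

We set $\ve=p-2$ and, for $\xi\in\R^{2n}$,
\[
\ba(\xi)=|\xi|^{\ve}\xi,\qquad \bb(\xi)=\ba(\xi)-\xi,\qquad \ell(\xi)=\xi\log|\xi| .
\]
With $\omega=(|\xi|+|\zeta|)^{\ve}$, one has
\begin{equation}\label{mono}
(\ba(\xi+\zeta)-\ba(\xi))\cdot\zeta\ge c\,\omega|\zeta|^2,\qquad |\ba(\xi+\zeta)-\ba(\xi)|\le C\omega|\zeta| .
\end{equation}
We use freely the Sobolev and Poincar\'e inequalities \cite{J}, the solvability of the Dirichlet problem with $W^{1,p}$ data, and the weak comparison principle. We also use the Caccioppoli, local boundedness and H\"older estimates for $p$-harmonic functions \cite{CDG}, whose constants are uniform for $p$ near $2$. The first two of these hold up to any portion of the boundary on which the function vanishes.

Fix $b\in[1/2,2]$. Let $M$ be the quotient of $\HH$ by the following left translations: by $2\pi$ in $t$, by arbitrary amounts in $y_n$, and, for $j<n$, by $b$ in $y_j$ and by $2\pi/(\lambda_jb)$ in $x_j$. Thus $x_n$ is the only unbounded variable on $M$. We consider functions on $M$ which change sign under $t\mapsto t+\pi$, so that
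\[
F=\sum_{m\ \rm odd}F_m(x,y)e^{imt}.
\]
We call $m$ the \emph{frequency}. We say that $F$ is \emph{symmetric} if $F(-x,y,-t)=\overline{F(x,y,t)}$. The inner product of two symmetric functions is real.

On frequency $m$ the operator $H_0=-\cL$ is a sum of harmonic oscillators. Its eigenvalues are $|m|\sum_j\lambda_j(2k_j+1)$, $k_j=0,1,\dots$, and they have finite multiplicity. Let $\cH^s$ be the Hilbert scale with norms $\|F\|_{(s)}=\|H_0^{s/2}F\|_{L^2}$. The fields \eqref{frame} map $\cH^s$ to $\cH^{s-1}$. Let $\cW^p$ be the Sobolev space of our functions with the norm $\|\nabla F\|_{L^p}$.

Since $Y_nF=\lambda_nx_n\partial_tF$ and $F$ has mean zero in $t$, we have
\begin{equation}\label{hardy}
\|(1+|x_n|)F\|_{L^p}\le C\|\nabla F\|_{L^p}.
\end{equation}
We combine this with the local Sobolev and Rellich theorems, H\"older's inequality and interpolation. For $p,q$ in a fixed neighborhood of $2$ we obtain, with uniform constants,
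\begin{equation}\label{embed}
\cW^p\subset L^q\ \text{ compactly},\qquad \cH^{1/4}\subset L^q\subset\cH^{-1/4}.
\end{equation}

Let $\be\in\R^{2n}$ be the unit vector corresponding to $Y_1$, and put
\[
\nabla_\ka=\nabla+\ka\be,\qquad \dv_\ka=\dv+\ka\be\,\cdot\,,\qquad H_\ka=-\dv_\ka\nabla_\ka .
\]
The function $e^{\ka y_1}F$ is $p$-harmonic if and only if
\begin{equation}\label{eq}
H_\ka F=\cE(F):=\dv_\ka\bb(\nabla_\ka F)+\ve\ka\,\be\cdot\ba(\nabla_\ka F).
\end{equation}
To first order in $\ve$ the right hand side is $\ve\cN(F)$, where
\[
\cN(F)=\dv_\ka\ell(\nabla_\ka F)+\ka\,\be\cdot\nabla_\ka F .
\]

On frequency $m>0$ the pair $X_1,Y_1$ is unitarily equivalent to a multiple of the pair $\partial_x$, $imx$ on $L^2(\R)$. Passing from $H_0$ to $H_\ka$ replaces $x$ by $x-i\ka/m$. We make this substitution in the Mehler kernel
\[
\Big(\frac{m}{2\pi\sinh 2ms}\Big)^{1/2}
e^{-\frac m4\tanh(ms)(x+x')^2-\frac m4\coth(ms)(x-x')^2},
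\]
and find that
\begin{equation}\label{mehler}
e^{-sH_\ka}=e^{\ka r}\,e^{rY_1}e^{-sH_0}e^{rY_1},\qquad r=\frac\ka m\tanh(ms).
\end{equation}
Here $e^{rY_1}$ is the unitary operator of composition with the flow of $Y_1$. Integration in $s$ shows that $H_\ka$ is invertible, and that
\begin{equation}\label{resolvent}
\|H_\ka^{-1}\|_{L^2\to L^2}\le e^{\ka^2/|m|}\qquad\text{on frequency }m.
\end{equation}
In particular, \eqref{eq} has no nontrivial solution when $p=2$.

For large $\ka$ we now write $H_\ka^{-1}=\cK+\cR$, where $\cK$ is the largest part. We define $\cK$ on one or two positive frequencies. It is extended by conjugation to their negatives, and by zero to all the others.

\smallskip
\emph{The case $n\ge2$.} We let $\tanh s_0=1/3$, and we set $\cK=\int_{s_0}^\infty e^{-sH_\ka}ds$ on frequency $1$.

\smallskip
\emph{The case $n=1$.} On frequency $m$ we have $H_\ka=-\partial_x^2+w_m^2$, where $w_m=mx-i\ka$. For $m=1,3$, let $\phi_m^+$ be the null solution which decays at $+\infty$ and satisfies $\phi^+_m(0)=1$. It is a multiple of the parabolic cylinder function $D_{-1/2}(\sqrt{2/m}\,w_m)$. Recall that $D_{-1/2}(z)=z^{-1/2}e^{-z^2/4}(1+O(z^{-2}))$ in closed subsectors of $|\arg z|<3\pi/4$, see \cite[\S12.9]{O}. Hence, for real $x\ge0$ and for complex $|x|\le\ka/10$,
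\begin{equation}\label{wkb}
\phi_m^+(x)=e^{i\ka x-mx^2/2}\,(1+imx/\ka)^{-1/2}\,(1+O(\ka^{-2})).
\end{equation}
Let $\phi_m(x)=\phi_m^+(x)$ and $\phi_m(-x)=\overline{\phi_m^+(x)}$ for $x\ge0$. Then $H_\ka\phi_m=\sigma_m\delta_0$, where $1/\sigma_m$ is the value of the Green function at $(0,0)$. By \eqref{mehler},
\begin{equation}\label{sigma}
\sigma_m\asymp\ka e^{-\ka^2/m}.
\end{equation}
The equation for $\phi_m$ also gives $\|\phi_m\|_{(4/3)}\le\ka^C$. On the frequencies $m=1,3$ we set
\[
\cK f=\sigma_m^{-1}\phi_m\int_\R f\phi_m\,dx .
\]

\begin{lemma}\label{L:R}
Let $\tau=1/3$ if $n\ge2$, and $\tau=1/5$ if $n=1$. Then the norm of $\cR-H_0^{-1}:\cH^{-5/4}\to\cH^{4/3}$ is at most $\ka^Ce^{\tau\ka^2}$.
\end{lemma}

\begin{proof}
We first check this bound for $\cR:L^2\to L^2$. If $n\ge2$, it follows from \eqref{mehler} and \eqref{resolvent}. If $n=1$, only the frequencies $1$ and $3$ need attention. There $\cR$ is the inverse of $H_\ka$ on the two half-lines, with a Dirichlet condition at $0$. For $x>x'>0$ its kernel is $\phi_m(x)\phi_m(x')\int_0^{x'}\phi_m^{-2}$, which is $O(e^{-(x-x')^2/2})$ by \eqref{wkb}.

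The same bound holds for $\cK H_\ka:\cH^{3/4}\to L^2$ and for $H_\ka\cK:\cH^{-5/4}\to\cH^{-2/3}$. Indeed, on the relevant frequencies both equal $e^{-s_0H_\ka}$ if $n\ge2$. If $n=1$, they are $f\mapsto f(0)\phi_m$ and $f\mapsto(\int f\phi_m)\delta_0$.

Finally, $B=H_\ka-H_0=-2\ka Y_1-\ka^2$ has order one, and
\[
\cR=(I-\cR B-\cK H_\ka)H_0^{-1},\qquad \cR-H_0^{-1}=-H_0^{-1}(B\cR+H_\ka\cK).
\]
Applying the first identity twice, we bound $\cR:\cH^{-5/4}\to L^2$. Applying the second one twice, we obtain the lemma.
\end{proof}

\section{Localized $p$-harmonic functions}\label{S:loc}

In this section we solve \eqref{eq}. The next lemma takes care of the part $\cR$ of the inverse.

\begin{lemma}\label{L:red}
Fix $C_0$, let $\ka_0$ be large, and suppose that $|\ve|\le e^{-(\tau+1/9)\ka_0^2}$. Let $\cB$ be the set of real symmetric $f\in\cW^p$ with $\|\nabla f\|_{L^p}\le e^{-\ka_0^2/10}$. Let $|\ka-\ka_0|\le1$, and let $F_0$ be real and symmetric, with $\|F_0\|_{(5/4)}\le\ka^{C_0}$.

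{\rm (i)} For $f\in\cB$ one has $\|\cE(F_0+f)-\ve\cN(F_0)\|_{(-5/4)}\le|\ve|e^{-\ka^2/20}$.

{\rm (ii)} There is a continuous map $(\ka,F_0,f)\mapsto\Phi(f)\in\cB$ such that $\Phi(f)=f$ implies $f=\cR\cE(F_0+f)$. Its range is precompact when $F_0$ stays in a compact subset of $\cH^{5/4}$.
\end{lemma}

\begin{proof}
For a small fixed $\eta>0$ and $|\ve|<\eta/2$ we have
\begin{gather*}
|\ve|^{-1}|\bb(\xi)|+\ve^{-2}|\bb(\xi)-\ve\ell(\xi)|\le C(|\xi|^{1-\eta}+|\xi|^{1+\eta}),\\
|\ell(\xi+\zeta)-\ell(\xi)|\le C\big(|\zeta|^{1-\eta}+|\zeta|(|\xi|+|\zeta|)^\eta\big).
\end{gather*}
Together with \eqref{embed}, these inequalities give (i). Writing $F=F_0+f$, they also give $\|\cE(F)\|_{(-5/4)}\le|\ve|\ka^C$.

To prove (ii), write $\cE(F)=\dv\bb(\nabla_\ka F)+\cE'(F)$, and put
\[
w=(\cR-H_0^{-1})\cE(F),\qquad \Xi=\nabla(F_0+w)+\ka F\be .
\]
Lemma \ref{L:R} gives $\|w\|_{(4/3)}\le|\ve|\ka^Ce^{\tau\ka^2}$. Hence $\|\Xi\|_{L^q}\le\ka^C$ for all $q$ near $2$. Let $r\in\cW^p$ be the unique solution of the convex variational problem
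\[
-\dv\big(\ba(\Xi+\nabla r)-\Xi\big)=\cE'(F).
\]
It is symmetric by uniqueness. Testing with $r$, we find that
\begin{align*}
\int(\ba(\Xi+\nabla r)-\ba(\Xi))\cdot\nabla r&=\int\cE'(F)r-\bb(\Xi)\cdot\nabla r\\
&\le|\ve|\ka^C\|\nabla r\|_{L^p}.
\end{align*}
By \eqref{mono}, and since $|\ve|^{\ve}\to1$, it follows that $\|\nabla r\|_{L^p}\le|\ve|\ka^C$. Thus $\Phi(f):=w+r$ belongs to $\cB$.

By \eqref{embed}, the data $w$, $\Xi$ and $\cE'(F)$ vary continuously in compact subsets of $\cH^{5/4}$, $L^p\cap L^{p'}$ and $(\cW^p)^*$, respectively. By \eqref{mono}, $r$ depends continuously on these data. At a fixed point we have $\Xi+\nabla r=\nabla_\ka F$. The equation for $r$ then reads $H_0r=\cE(F)$, and so $f=\cR\cE(F)$.
\end{proof}

To solve \eqref{eq} it remains to arrange that
\begin{equation}\label{bif}
F_0=\cK\,\cE(F_0+f).
\end{equation}

\begin{proposition}\label{P:exist}
For every sufficiently small $\ve\ne0$ there are $\ka$ and a real solution $F\in\cW^p$ of \eqref{eq}, such that $\ka\to\infty$ as $\ve\to0$ and
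\[
\|F-\re(e^{i\ka x_1}\tilde G)\|_{L^p(|x_n|<5)}\le e^{-c\ka^2}.
\]
Here $\tilde G$ has a single frequency, $1$ or $3$. On $\{|x_n|<5\}$ its horizontal derivatives of each order are bounded, and at every point one of those of order at most $n-1$ has modulus at least $c$. The constants do not depend on $\ve$.
\end{proposition}

\subsection{Proof of Proposition \ref{P:exist} when $n\ge2$}

Write $z=y_1+ix_1$, let $z'$ denote the other horizontal variables, and put $a=2\pi/b$. The lowest eigenvalue $E=\sum\lambda_j$ of $H_0$ on frequency $1$ is simple, and the next one is $E+2$. The normalized ground state is the symmetric function
\[
G_0=e^{it}\theta(z)\Theta(z'),\qquad \theta(z)=\sum_{k\in\mathbb Z}e^{iaky_1-(x_1+ak)^2/2}.
\]
Here $\Theta$ is the product of a constant, $n-2$ similar theta functions, and $e^{-\lambda_nx_n^2/2}$. Modulo the lattice, $\theta$ has the single zero $z_0=(b+ia)/2$. There $\theta$ is, to first order, a nonzero multiple of $z-z_0$. The function
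\[
\vartheta(y)=e^{iay/2}\theta(y+ia/2)=\sum_ke^{ia(k+\frac12)y-a^2(k+\frac12)^2/2}
\]
is real, and it satisfies $\vartheta(y+b)=-\vartheta(y)$, $\vartheta(0)>0$ and $\vartheta'(b/2)<0$.

Put $D=e^{\ka Y_1}$, so that $DG(z,z',t)=e^{i\ka x_1}G(z+\ka,z',t)$ on frequency $1$. Let $\sigma=\ka^2(1-\tanh s)$. By \eqref{mehler}, $\cK=\Lambda D\cS D$, where
\[
\Lambda(\ka)=\int_{s_0}^\infty e^{\ka^2\tanh s-Es}ds,\qquad
\cS=\int e^{-\sigma Y_1/\ka}e^{-s(H_0-E)}e^{-\sigma Y_1/\ka}\,d\mathbb P,
\]
and $\mathbb P$ is the probability measure obtained by normalizing the integrand of $\Lambda$. In the variable $\sigma\in(0,2\ka^2/3)$, its density is comparable to $\sigma^{E/2-1}e^{-\sigma}$. We have $\Lambda\asymp\ka^{-E}e^{\ka^2}$ and $\Lambda'/\Lambda\ge2\ka/3$.

Fix a large integer $k$. For a constant $K$, to be chosen later, let $\mathcal C$ be the set of symmetric $h$ of frequency $1$ with $\|h\|_{(-k)}\le K$ and $\langle h,G_0\rangle=1$. This set is convex, and compact in $\cH^{-k-1}$.

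Between any two spaces of the scale, $e^{-s(H_0-E)}$ differs from the projection onto $G_0$ by $O(e^{-2s})=O(\sigma/\ka^2)$. The norm of $e^{rY_1}$ on each space grows polynomially in $r$. Taylor's formula therefore gives, for $h\in\mathcal C$ and in every $\cH^l$,
\begin{equation}\label{G}
G:=\cS h=\alpha G_0-\beta\ka^{-1}Y_1G_0+O(\ka^{-2}),
\end{equation}
where $\alpha=1+O(1/\ka)$, and $\beta=\int\sigma\,d\mathbb P$ is real and bounded. We take $F_0=\re DG$. The next lemma says that the nonlinearity acts as a source concentrated on $\{z=z_0\}$.

\begin{lemma}\label{L:vortex}
Let $\ka\to\infty$ and $b\to1$. Uniformly for $h\in\mathcal C$, and for $\Psi$ of frequency $1$ with $\|\Psi\|_{(k)}\le1$, we have
\begin{multline*}
\langle D\cN(F_0),\Psi\rangle\\
=\frac{\pi e^{i\ka a}}{2\ka}\int\partial_{y_1}G_0(z_0,z',t)\,\overline{\Psi(z_0-2\ka,z',t)}\,dz'dt+o(\ka^{-1}).
\end{multline*}
\end{lemma}

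\begin{proof}
Let $\bn=\nabla z$. Its $X_1$ and $Y_1$ components are $i$ and $1$, and the others vanish. For $\zeta\in\mathbb C$ we have $|\re(\zeta\bn)|=|\zeta|$ and $\re(\zeta\bn)\cdot\bar\bn=\zeta$. Set
\[
\xi=\re(G\bn+\ka^{-1}\nabla G),\qquad \psi=\overline{(\Psi\bn-\ka^{-1}\nabla\Psi)}(z-2\ka,z',t).
\]
On frequency $1$ we have $X_1D=D(X_1+i\ka)$, and so $\nabla_\ka F_0=\ka D\xi$. Integration by parts gives
\[
\langle D\cN(F_0),\Psi\rangle=\ka^2\int_M\ell(\xi)\cdot\psi\,e^{2i\ka x_1}+O(\ka^{-2}).
\]
The terms which are linear in $\xi$ have been absorbed in the error, since they are oscillatory integrals of smooth functions.

Choose $0\le\chi\in C_0^\infty(\mathbb C)$ whose lattice translates sum to $1$, with $\chi=1$ near $z_0$. The last integral is then the integral, over the slices $(z',t)$, of
\[
J=\int_{\mathbb C}\chi\,\ell(\xi)\cdot\psi\,e^{2i\ka x_1}dx_1dy_1 .
\]
By \eqref{G}, in $C^4(\operatorname{supp}\chi)$,
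\begin{gather*}
\xi=\re(G_0\bn)+O(\mu/\ka),\\
\mu(z')=|\Theta|+|\nabla(e^{it}\Theta)|+\ka^{-1}(1+|x_n|)^{-4}.
\end{gather*}
We may normalize $\xi$ on each slice. Indeed, $\ell(s\xi)=s\ell(\xi)+s\xi\log s$, and the linear term contributes $O(\ka^{-4}s|\log s|)$ to $J$. Call a slice \emph{bad} if $|\Theta|<C_1\mu/\ka$, where $C_1$ is large, and \emph{good} otherwise.

\emph{Bad slices.} For any $\xi$ in the unit ball of $C^4$ we have $|J|\le C\ka^{-2}\log\ka$. To see this, replace $\ell(\xi)$ by $\frac12\xi\log(|\xi|^2+\ka^{-4})$, at a cost $O(\ka^{-2})$. Then integrate by parts twice in $x_1$, and use for each component $\xi_j$ that
\[
\int\frac{\chi\,(\partial_{x_1}\xi_j)^2}{|\xi_j|+\ka^{-2}}
=-\int\partial_{x_1}(\chi\,\partial_{x_1}\xi_j)\sgn(\xi_j)\log(1+\ka^2|\xi_j|)\le C\log\ka .
\]
On a bad slice $\|\xi\|_{C^4}\le C\mu/\ka$, and hence $|J|\le C\mu\ka^{-3}\log\ka$. The bad slices lie in $\{|\Theta|\le C/\ka\}$, and the integral of $\mu$ over this set is $O(\ka^{-c})$. Their total contribution is $o(\ka^{-3})$.

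\emph{Good slices.} Here the $X_1$ and $Y_1$ components of $\xi$ have exactly one common zero $z_*$ in $\operatorname{supp}\chi$, and $|\xi|\ge c|\Theta||z-z_*|$. Consequently
\[
|\partial_{x_1}^j\ell(\xi/|\Theta|)|\le C|z-z_*|^{1-j},\qquad j=2,3,4.
\]
We integrate by parts twice, split the integral by a smooth cutoff at $|z-z_*|=T/\ka$, and integrate by parts twice more in the outer part. The two parts are $O(|\Theta|T\ka^{-3})$ and $O(|\Theta|T^{-1}\ka^{-3})$, respectively.

We may therefore pass to the limit in $\ka^3J$, slice by slice, in the variable $w=\ka(z-z_0)$. If $\Theta(z')\ne0$, then \eqref{G} gives, locally in $C^2$,
\[
\ka\xi=\re\big(\partial_{y_1}G_0(z_0,z',t)\,(w+1-\beta)\,\bn\big)+o(1).
\]
The real shift $1-\beta$ does not affect the phase $e^{2i\ka x_1}=e^{i\ka a}e^{2i\im w}$. Away from the origin the Fourier transform of $\log|w|$ is $-2\pi|\cdot|^{-2}$. Hence, as an oscillatory integral, $\int w\log|w|\,e^{2i\im w}=\pi/2$. This proves the lemma.
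\end{proof}

For $\Psi=G_0$ the main term in Lemma \ref{L:vortex} is a positive multiple of $\ka^{-1}\vartheta'(b/2)\vartheta(b/2-2\ka)$. We use the period $b$ to select its sign.

Given a small $\ve\neq0$, define $\ka_0$ by $|\ve|\Lambda(\ka_0)=\ka_0$. Choose an integer $j$ with $|j-2\ka_0|\le2$ and $(-1)^j=-\sgn\ve$, and put $b=2\ka_0/(j+\frac12)$. Then $\vartheta(b/2-2\ka_0)=(-1)^j\vartheta(0)$. Let $I=\{|\ka-\ka_0|\le\ka_0^{-1/2}\}$. For $(\ka,h,f)\in I\times\mathcal C\times\cB$, let $g$ be the part of frequency $1$ of $D\cE(F_0+f)$. By Lemmas \ref{L:red} and \ref{L:vortex},
\[
\langle g,G_0\rangle=(c_1+o(1))\,|\ve|/\ka,\qquad \|g\|_{(-k)}\le(C_2+o(1))\,|\ve|/\ka,
\]
where $c_1,C_2>0$ do not depend on $K$. We take $K=2C_2/c_1+\|G_0\|_{(-k)}$, and we define $h'$ and $\ka'$ by
\[
h'=g/\langle g,G_0\rangle,\qquad 2\Lambda(\ka')\langle g,G_0\rangle=1 .
\]
For small $\ve$ we have $h'\in\mathcal C$ and $|\ka'-\ka_0|\le C/\ka_0$. By Schauder's theorem, the map $(\ka,h,f)\mapsto(\ka',h',\Phi(f))$ has a fixed point. At this point
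\[
\cK\cE(F_0+f)=2\Lambda\re D\cS g=\re D\cS h=F_0,
\]
which is \eqref{bif}. We set $\tilde G=G(z+\ka,z',t)$. Its properties follow from \eqref{G}, because $G_0$ vanishes to order at most $n-1$. \qed

\subsection{Proof of Proposition \ref{P:exist} when $n=1$}

The ground state now has no zeros, and we create critical points by mixing two frequencies. Fix a small $\gamma>0$. We let $\ka\to\infty$ and $x_0/\ka\to\gamma$, and we take
\[
F_0=\re(a_1\phi_1e^{it}+a_3\phi_3e^{3it}),\qquad a_3=1,\quad a_1\in\R,\quad \sgn a_1=\sgn\ve .
\]
Put $h_m=a_m\phi_m^+$, $\mathsf h=e^{\ka y}(h_1e^{it}+h_3e^{3it})$ and $Z=\frac12(X_1+iY_1)$. Let $P,V,S,W$ be the products of $e^{-\ka y}$ with $Z\mathsf h$, $\bar Z\mathsf h$, $Z^2\mathsf h$, $\bar Z^2\mathsf h$, respectively. By \eqref{wkb} their Fourier coefficients are, up to factors $1+O(\ka^{-2})$,
\[
P_m=-w_mh_m,\quad V_m=-\frac{m}{4w_m}h_m,\quad S_m=w_m^2h_m,\quad W_m=O(\ka^{-2})h_m .
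\]
Such factors do not affect the computation below, and we will omit them. We put $\rho=P_3/P_1$, and we determine $|a_1|$ by the condition $|\rho(x_0)|=1$. We also set
\[
A=|h_1(x_0)|^2\asymp e^{-3x_0^2},\qquad \nu(x)=|w_3/w_1|,\qquad \alpha_m=\arctan(mx/\ka).
\]
Then $|\rho|=|e^{x_0^2-x^2}|(1+O(\gamma))$ for $|x|\le3x_0$. For real $x$,
\begin{equation}\label{rho}
\rho=\sgn\ve\,|\rho|e^{i(\alpha_3-\alpha_1)/2},\qquad \frac{h_3}{h_1}=\frac{\rho w_1}{w_3}=\frac{\bar\rho}{\nu}.
\end{equation}

\begin{lemma}\label{L:cross}
The real numbers $M_m=2a_m\int_\R\cN(F_0)_m\phi_m\,dx$ satisfy
\begin{align*}
M_1&=\ka A\big(4\gamma^2\sin(2\ka x_0)+O(\gamma^3)+o(1)\big),\\
M_1+\nu(x_0)M_3&=\sgn\ve\;\ka A\big(\tfrac43\gamma^3+O(\gamma^4)+o(1)\big),
\end{align*}
with absolute constants in the $O$-terms.
\end{lemma}

\begin{proof}
\emph{Step 1: a formula for $\cN$.} In the weak form of $M_m$ we insert a cutoff which equals $1$ on $|x|\le2x_0$ and is supported in $|x|\le3x_0$. By \eqref{wkb} the error is $o(A)$. On this support, \eqref{sigma} and Gronwall's inequality show that $\phi_m-\phi_m^+=O(e^{-\ka^2/4})$ in the Lipschitz norm. With another error $o(A)$, we may thus replace $e^{\ka y}F_0$ by the harmonic function $U_0=\re\mathsf h$. For this function $\cN=e^{-\ka y}\nabla\log|\nabla U_0|\cdot\nabla U_0$, that is,
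\begin{equation}\label{N}
\cN=\re\frac{(\bar P+V)(S+\bar W)}{P+\bar V}.
\end{equation}

\emph{Step 2: removal of the small terms.} Let $\cM=2\re(\bar PS/P)$ and $x_*=x_0-1/x_0$. On $x_*\le|x|\le3x_0$ we have $|\cN|+|\cM|\le C\ka^2|h_1|$. Dominated convergence in the variables $\ka(|x|-x_0)$ and $t$ shows that replacing $2\cN$ by $\cM$ in this region costs $o(\ka A)$.

On $|x|\le x_*$ the integrand is much larger than $A$, and we have to use its oscillation. Expand \eqref{N} in powers of $\bar V/P$. Each of $P,V,S,W$ contains the factor $e^{i\ka x}$. Hence each term of the expansion contains a factor $e^{ik\ka x}$, and we call the odd integer $k$ its degree. The other factor extends holomorphically to the square $|\re x|+|\im x|\le x_*$, because $|\rho|\ge2$ there. (A function $\overline{g(x)}$ is continued as $\overline{g(\bar x)}$.)

If $k\ne-1$, we move the integral of the product with $h_m$ to the two upper sides of the square when $k>0$, and to the two lower sides when $k<0$. There the exponential factor is at most $e^{-2\ka|\im x|}$. For the terms which do not belong to $\cM$, the other factors add up to $O(Ae^{Cx_0|\im x|})$. These terms therefore contribute $O(A/\ka)$.

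Apart from $\bar PS/P$, the terms of degree $-1$ in $2\cN$ are $V\bar W/P$, $-|V|^2S/P^2$ and $B:=\overline{VS/P}$. Since $|\rho|>1$, the first two have only negative frequencies. We conclude that
\begin{equation}\label{M}
M_m=\int_{-2x_0}^{2x_0}\cM_mh_m\,dx+\int_{-x_*}^{x_*}B_mh_m\,dx+o(\ka A).
\end{equation}

\emph{Step 3: the second integral.} We have
\begin{equation}\label{SP}
\frac SP=-w_3+\frac{2x}{1+\rho e^{2it}},\qquad V=V_1e^{it}\Big(1+\frac{3w_1^2}{w_3^2}\rho e^{2it}\Big).
\end{equation}
Expansion in powers of $1/\rho$ gives
\[
\bar B_1=2xV_1(1-3w_1^2/w_3^2)/\rho,\qquad B_3=-B_1/\bar\rho .
\]
By \eqref{rho}, it follows that
\[
B_1h_1=-i\sgn\ve\,A\,\frac x\ka\,(1+O(\gamma)),\qquad B_3h_3=-\frac{B_1h_1}{\nu(x)} .
\]
The leading term is odd in $x$, and $\nu=1+O(\gamma^2)$. Thus the second integral in \eqref{M} contributes $O(\gamma^3\ka A)$ to $M_1$, and $O(\gamma^4\ka A)$ to $M_1+\nu(x_0)M_3$.

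\emph{Step 4: the first integral.} We expand \eqref{SP} separately for $|\rho|<1$ and for $|\rho|>1$. Using \eqref{rho}, we find that
\begin{align*}
\cM_1h_1={}&w_1h_1^2\big[\bar w_1+2x\min(1,|\rho|^2)\big]+2x\bar w_1|h_1|^2\rho\,(1-|\rho|^2)_+,\\
\cM_3h_3={}&w_3h_3^2\big[\bar w_1+2x(1-|\rho|^{-2})_+\big]\\
&-2x\nu^{-1}\bar w_1|h_1|^2\rho|\rho|^2(1-|\rho|^2)_+ .
\end{align*}
After the deformation of Step 2, only the points within $O(1/\ka)$ of $\pm x_0$ contribute to leading order. The two contributions are complex conjugate. At $x=x_0+s$ we may replace $h_m$ by $h_m(x_0)e^{-w_ms}$ and $\rho$ by $\rho(x_0)e^{-2x_0s}$, and freeze the other coefficients. From now on all quantities are evaluated at $x_0$.

Consider the first term in either formula. By Cauchy's theorem, its deformed integral over $s<0$ is minus the integral of the same analytic expression over $s>0$. Since $w_3=w_1+2x_0$, the first terms contribute
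\begin{align*}
2x_0w_1h_1^2\int_0^\infty(e^{-4x_0s}-1)e^{-2w_1s}ds&=-\frac{2x_0^2h_1^2}{w_3},\\
2x_0w_3h_3^2\int_0^\infty(e^{4x_0s}-1)e^{-2w_3s}ds&=\frac{2x_0^2h_3^2}{w_1}=\frac{2x_0^2h_1^2}{\nu w_3}.
\end{align*}
The second terms contribute $A\bar w_1\rho/4$ and $-A\bar w_1\rho/(12\nu)$. Therefore the first integral in \eqref{M} contributes
\[
2\re\Big(-\frac{2x_0^2h_1^2}{w_3}+\frac A4\bar w_1\rho\Big)\ \text{ to }M_1,\qquad
\frac A3\re(\bar w_1\rho)\ \text{ to }M_1+\nu M_3 .
\]
It remains to observe that $h_1^2/w_3=iA\ka^{-1}e^{2i\ka x_0}(1+O(\gamma))$, and that
\[
\re(\bar w_1\rho)=\sgn\ve\,|w_1|\sin\frac{3\alpha_1-\alpha_3}2=\sgn\ve\;\ka\,(4\gamma^3+O(\gamma^5)+o(1)).\qedhere
\]
\end{proof}

Given a small $\ve\ne0$, define $\ka_0$ by $|\ve|=e^{-(1/3-3\gamma^2)\ka_0^2}$. Lemma \ref{L:red} applies, since $\frac13>\frac15+\frac19$ and $\gamma$ is small. Let $j$ be the integer part of $\gamma\ka_0^2/\pi$. For $(\omega,\ka)$ in the rectangle $[-\frac\pi2,\frac\pi2]\times[\ka_0-1,\ka_0+1]$, define $x_0$ by $2\ka x_0=2\pi j+\omega$. Equation \eqref{bif} says that the two real numbers
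\[
d_m=2a_m\int_\R\cE(F_0+f)_m\phi_m\,dx-\sigma_ma_m^2,\qquad m=1,3,
\]
vanish. By Lemma \ref{L:red}(i), Lemma \ref{L:cross} and \eqref{sigma}, uniformly for $f\in\cB$,
\begin{align*}
\Psi_1&:=\frac{d_1}{\ve\ka A}=4\gamma^2\sin\omega+O(\gamma^3)+o(1),\\
\Psi_2&:=\frac{d_1+\nu(x_0)d_3}{|\ve|\ka A}=\frac43\gamma^3+O(\gamma^4)+o(1)-\frac{\nu(x_0)\sigma_3}{|\ve|\ka A}.
\end{align*}
The logarithm of the last fraction is
\[
\tfrac13(\ka_0^2-\ka^2)+3\gamma^2\ka_0^2(\ka_0^2/\ka^2-1)+O(1),
\]
and it tends to $\mp\infty$ at $\ka=\ka_0\pm1$. Hence $\pm\Psi_1>0$ when $\omega=\pm\pi/2$, and $\pm\Psi_2>0$ when $\ka=\ka_0\pm1$.

We now apply Schauder's theorem to the map which sends $f$ to $\Phi(f)$, and $(\omega,\ka)$ to the point of the rectangle nearest to $(\omega-\Psi_1,\ka-\Psi_2)$. In view of the signs, a fixed point cannot lie on the boundary of the rectangle. So $\Psi_1=\Psi_2=0$ at a fixed point, and \eqref{bif} holds. Since $|a_1|\asymp e^{-x_0^2}$, we may take $\tilde G=e^{3it-i\ka x}\phi_3^+$. \qed

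\section{Proof of Theorem \ref{T:sheet}}\label{S:sheet}

We need a doubling property for solutions which are close to a polynomial. Degrees and Taylor polynomials are understood in the homogeneous sense of \cite{FS}.

\begin{lemma}\label{L:doubling}
For each $N$ there exist $\eta,\ve_1,C>0$ with the following property. Let $|p-2|<\ve_1$, and let $u$ be $p$-harmonic in $B=B(g,r_0)$. Suppose that $\sup_B|u-P|<\eta\osc_BP$ for some polynomial $P$ of degree at most $N$. Then $\osc_{B(g,2r)}u\le C\osc_{B(g,r)}u$ for all $r\le r_0/2$.
\end{lemma}

\begin{proof}
We may assume that $B=B_1$, $P(0)=0$ and $\osc_BP=1$. Let $\varrho>0$ be small. If $\ve_1$ is small in terms of $\eta$ and $\varrho$, then the H\"older and Caccioppoli estimates and compactness provide a harmonic function $h$ with $|u-h|\le\eta\varrho^{N+1}$ in $B_{1/2}$.

The polynomial $\cL(h-P)=-\cL P$ is $O(\eta)$ as a distribution, and hence in every norm. By interior estimates, $h-P=O(\eta)$ in $C^\infty(B_{1/4})$. Let $P'$ be the Taylor polynomial of degree $N$ of $h$. For small $\eta$ we obtain
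\[
\sup_{B_\varrho}|u-P'|\le C\eta\varrho^{N+1},\qquad \osc_{B_\varrho}P'\ge c\varrho^N\osc_{B_1}P'\ge c\varrho^N/2 .
\]
If $\varrho$ is small, the hypothesis thus holds again in $B_\varrho$, and $\osc_{B_\varrho}u\ge c'\varrho^N\osc_{B_1}u$. The lemma follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sheet}]
Let $U=e^{\ka y_1}F$, where $F$ is given by Proposition \ref{P:exist}. Put $\phi=c\min(x_n^2,T)$ and $g=e^\phi F$. Testing \eqref{eq} with $e^{p\phi}F$ gives
\[
\|\nabla g\|_{L^p}\le C\|(\ka+2c|x_n|)g\|_{L^p}.
\]
For small $c$, \eqref{hardy} then yields $\|x_ng\|_{L^p}\le C\ka\|g\|_{L^p}$. Hence $\|g\|_{L^p}\le2\|g\|_{L^p(|x_n|\le2C\ka)}$. Letting $T\to\infty$, we see that $e^{cx_n^2}F\in L^p(M)$. The local boundedness estimate now gives \eqref{decay}, with a smaller $c$.

We turn to \eqref{nondeg}. Let $N=n+3$, let $\mathsf h=e^{\ka(y_1+ix_1)}\tilde G$, and let $U_0=\re\mathsf h$. Consider a point $g_0$ with $|x_n|\le3$. After a translation we may assume that $y_1=0$ at $g_0$. By Proposition \ref{P:exist} and the H\"older estimate, $|U-U_0|\le e^{-c\ka^2}$ in $B(g_0,1)$.

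If $m$ is the frequency of $\tilde G$, then $\mathsf h=-m^{-2}\partial_t^2U_0-im^{-1}\partial_tU_0$. Therefore some horizontal derivative of $U_0$, of order between $1$ and $N$, has modulus at least $\ka^{-C}$ at $g_0$. The derivatives of order $N+1$ are bounded by $\ka^C$ in $B(g_0,1/\ka)$. So Lemma \ref{L:doubling} applies to $U$, with $r_0=\ka^{-3C}$ and with $P$ the Taylor polynomial of $U_0$.

We conclude as in \cite{GLi}. For all small balls $B=B(g_0,r)$, the Caccioppoli, doubling, local boundedness and Poincar\'e inequalities give
\[
\Big(\frac1{|B|}\int_{2B}|\nabla U|^p\Big)^{1/p}\le\frac Cr\osc_{4B}U\le\frac Cr\osc_{B/2}U\le\frac C{|B|}\int_B|\nabla U| .
\]
Here the oscillations are positive, and $C$ does not depend on $p$. Thus, on these balls, $|\nabla U|$ is a doubling weight which satisfies a reverse H\"older inequality. Such a weight has a locally integrable negative power $|\nabla U|^{-\delta}$, where $\delta>0$ depends only on the constants; see \cite{CF} and \cite[Chapter I]{ST}. If $2Q|p-2|\le\delta$, then \eqref{nondeg} follows, because $e^{-\ka y_1}|\nabla U|$ is a function on $M$.
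\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

We fix $p$ and $U$ as in Theorem \ref{T:sheet}, with $2Q|\ve|\le1$. Constants may now depend on $p$. Let $\Omega=(-1,1)^{2n+1}\subset\HH$. Boundary values are understood in the $W^{1,p}$ sense. The integral curves of $Y_1$ preserve $x_n$, and they leave $\Omega$ within time $2$. Consequently, on every slab $T=\Omega\cap\{s<x_n<s'\}$,
\begin{equation}\label{poincare}
\|v\|_{L^r(T)}\le2\|\nabla v\|_{L^r(T)},\qquad v\in W^{1,p}_0(\Omega),\quad 1\le r\le p .
\end{equation}
The next lemma describes the effect of one screen.

\begin{lemma}\label{L:screen}
Let $L$ be sufficiently large, let $d=L^{-1/4}$, and let $-\frac12\le s\le0$. There exists a function $\varphi$, supported in $\{s<x_n<s+d\}$, with
\[
\|\varphi\|_{L^\infty(\Omega)}+\|\nabla\varphi\|_{L^p(\Omega)}\le e^{-L/4}
\]
and with the following property. Suppose that $u\in W^{1,p}(\Omega)$ is $p$-harmonic, vanishes on $\partial\Omega\cap\{x_n>s\}$, and satisfies $|u|\le e^{-L}$ for $x_n>s$. Then the $p$-harmonic function $u'$ with boundary values $u+\varphi$ satisfies
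\[
|u'|\le e^{-(1+|\ve|/5)L}\qquad\text{for }x_n>s+d .
\]
\end{lemma}

\begin{proof}
Put $\alpha=e^{-L}$. The symbol $\lessapprox$ denotes an inequality up to a factor $e^{o(L)}$. We call a quantity \emph{negligible} if it is $O(e^{-L^{9/8}})$. We use the coordinate $\sigma=10(x_n-s)/d$, and we write $\Omega(i,j)=\Omega\cap\{i<\sigma<j\}$.

Let $R=L^{7/8}$, and let $\delta_R$ be the group dilation. Let $g_0$ be the point of the $x_n$-axis at which $\sigma=5$. Set
\[
V(g)=\sqrt\alpha\;U(\delta_R(g_0^{-1}g)),\qquad \Sigma=\Omega\cap\{|x_n-x_n(g_0)|<1/R\}.
\]
Note that $R=o(L)$, whereas $R^2d^2=L^{5/4}$. By \eqref{decay} and Caccioppoli's inequality, $\|V\|_{L^\infty}+\|\nabla V\|_{L^p}\lessapprox\sqrt\alpha$ on $\Omega$. The same norms on $\{|\sigma-5|>1/2\}$ are negligible. With $q=2Q$, \eqref{nondeg} gives
\begin{equation}\label{nd}
\big\||\nabla V|^{-|\ve|}\big\|_{L^q(\Sigma)}\lessapprox\alpha^{-|\ve|/2}.
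\end{equation}
We take $\varphi=\chi V$, where the cutoff $\chi(\sigma)$ equals $1$ on $[\frac92,\frac{11}2]$ and is supported in $(4,6)$.

Let $\eta(\sigma)$ be a cutoff which equals $1$ for $\sigma\le1$ and $0$ for $\sigma\ge2$. Put
\[
w=\eta u+\varphi,\qquad v=u'-w\in W_0^{1,p}(\Omega),\qquad \omega=(|\nabla w|+|\nabla v|)^{\ve},
\]
and let $T=\Omega(1,\frac92)\cup\Omega(\frac{11}2,\infty)$. By Caccioppoli's inequality, the norms of $\nabla u$ and $\nabla w$ in $L^p(T)$ are $\lessapprox\alpha$. We test the equations for $u'$, $u$ and $V$ with $v$, $\eta v$ and $\chi v$, respectively. This gives
\begin{align*}
\int(\ba(\nabla u')-\ba(\nabla w))\cdot\nabla v
={}&\int\ba(\nabla u)\cdot\nabla(\eta v)-\ba(\nabla(\eta u))\cdot\nabla v\\
&+\int\ba(\nabla V)\cdot\nabla(\chi v)-\ba(\nabla\varphi)\cdot\nabla v .
\end{align*}
The integrands on the right vanish outside $T$. By \eqref{mono} and \eqref{poincare}, $\int\omega|\nabla v|^2\lessapprox\alpha^{p-1}\|\nabla v\|_{L^p(T)}$. Since $|\nabla v|^p\le C(\omega|\nabla v|^2+|\nabla w|^p)$, we conclude that
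\begin{equation}\label{energy}
\int_\Omega\omega|\nabla v|^2\lessapprox\alpha^p,\qquad \|\nabla v\|_{L^p(T)}\lessapprox\alpha .
\end{equation}

\emph{The case $p>2$.} By \eqref{nd} and \eqref{energy}, and since $q\ve\le p$,
\[
\|\omega\|_{L^q(\Sigma)}\lessapprox\alpha^{\ve/2},\qquad \|\omega^{-1}\|_{L^q(\Sigma)}\lessapprox\alpha^{-\ve/2}.
\]
Let $r=2q/(q+1)$. H\"older's inequality, \eqref{energy} and \eqref{poincare} give
\[
\|v\|_{L^r(\Sigma)}+\|\nabla v\|_{L^r(\Sigma)}\lessapprox\alpha^{1+\ve/4}.
\]
We turn this into a pointwise bound, as in \cite{T}. On $\Sigma$ the function $v=u'-V$ is a difference of two solutions. Extend it by zero outside $\Omega$, and let $v_k=(\pm v-k)_+$ for $k\geq0$. If $\zeta$ is a cutoff in a ball of radius $1/R$ centered on $\{\sigma=5\}$, then \eqref{mono} gives $\int\omega\zeta^2|\nabla v_k|^2\le C\int\omega v_k^2|\nabla\zeta|^2$. Hence
\[
\|\nabla(\zeta v_k)\|_{L^r}^2\le C\|\omega\|_{L^q(\Sigma)}\|\omega^{-1}\|_{L^q(\Sigma)}\|v_k\nabla\zeta\|^2_{L^{r'}} .
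\]
Because $\frac1r-\frac1{r'}=\frac1q<\frac1Q$, the Sobolev exponent of $r$ exceeds $r'$. De Giorgi's iteration therefore applies. Its constant is polynomial in $R$ and in the product of the two norms of $\omega$, and is thus $e^{o(L)}$. We obtain $|u'-V|\lessapprox\alpha^{1+\ve/4}$ near $\{\sigma=5\}$. On $\partial\Omega\cap\{\sigma>5\}$ the difference $u'-V$ is negligible. By weak comparison, the same bound holds throughout $\Omega(5,\infty)$.

\emph{The case $p<2$.} On $\Omega(2,4)$ we have $u'=v$. By \eqref{energy}, \eqref{poincare} and local boundedness, $|u'|\lessapprox\alpha$ near $\{\sigma=3\}$. Comparison with $V$ then gives $|v|\lessapprox\alpha$ in $\Omega(3,\infty)$.

Let $\zeta(x_n)$ increase linearly from $0$ to $1$ across $\Sigma$, and be constant on either side. We test the equations for $u'$ and $V$ with $\zeta^2v$ and $\chi\zeta^2v$. Up to a negligible term we obtain, by \eqref{mono} and \eqref{nd},
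\[
\int\zeta^2\omega|\nabla v|^2\le CR^2\int_\Sigma|\nabla V|^{\ve}v^2\lessapprox\alpha^{2-|\ve|/2}=\alpha^{p+|\ve|/2}.
\]
On $\Omega(6,\infty)$ the integrand on the left is $|\nabla u'|^p$. By \eqref{poincare} and local boundedness, $|u'|\lessapprox\alpha^{1+|\ve|/(2p)}$ in $\Omega(7,\infty)$.

In both cases $|u'|\lessapprox\alpha^{1+|\ve|/4}$ in $\Omega(10,\infty)$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
As explained in Section \ref{S:intro}, we may assume that $\G=\HH$. Put
\[
L_j=(1+|\ve|/5)^jL_0,\qquad s_0=-\tfrac12,\qquad s_{j+1}=s_j+L_j^{-1/4}.
\]
We take $L_0$ so large that Lemma \ref{L:screen} applies and that $s_j<0$ for every $j$. Let $\varphi_j$ be the function which the lemma associates with $L_j$ and $s_j$. The series $\varphi=\sum_j\varphi_j$ converges uniformly and in $W^{1,p}(\Omega)$.

Let $h$ be a smooth function, supported in $\{x_n<-1/2\}$, with $|h|\le e^{-L_0}$. Let $u_j$ and $u_h$ be the $p$-harmonic functions in $\Omega$ with boundary values $h+\sum_{i<j}\varphi_i$ and $h+\varphi$, respectively. The maximum principle gives $|u_0|\le e^{-L_0}$. By Lemma \ref{L:screen} and induction, $|u_j|\le e^{-L_j}$ for $x_n>s_j$. By weak comparison, $u_j\to u_h$ uniformly. Therefore
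\[
u_h\equiv0\qquad\text{in }\Omega\cap\{x_n>0\}.
\]

Now choose $h\ge0$ which is positive on the face $\{x_n=-1\}$, and set $u=u_{h/2}$ and $v=u_h$. Weak comparison gives $u\le v$. The traces of $u$ and $v$ on that face are nonzero and different. Hence both functions are nonconstant, and $u\not\equiv v$.
\end{proof}

We finish with two comments. First, the proof shows that the set $\{x_n>0\}$ is insensitive to \emph{every} small smooth change $h$ of the boundary data beyond the screens. Second, Theorem \ref{T:sheet} is perturbative, and we do not know whether it holds for all $p\ne2$. The Gaussian decay in \eqref{decay} comes from the commutator $[X_n,Y_n]$, so our method leaves the problem in $\R^n$, $n\ge3$, open.

\end{document}
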